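\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Omg}{\Omega}
\newcommand{\bOmg}{\bar\Omega}
\newcommand{\Gam}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\grad}{\nabla}
\newcommand{\lap}{\Delta}
\newcommand{\curl}{\nabla\times}
\newcommand{\pe}{p_{\rm E}}
\newcommand{\ps}{p_{\rm S}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{Carrying the vorticity-direction criterion\\
to a no-slip wall in Navier-Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a three-dimensional Navier-Stokes flow in a smooth bounded
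domain with no-slip boundary conditions stays regular if, where the vorticity
is large, its direction is H\"older continuous in space with an exponent
greater than $\frac13$. This extends the Lipschitz criterion of Constantin and
Fefferman, and the $\frac12$-H\"older criterion of Beir\~ao da Veiga and
Berselli, to fluids that adhere to the wall. No bound on the rate of blow-up is
assumed. The proof has two ingredients: (i) a weighted form of the
Liu-Liu-Pego estimate, by which viscosity strictly dominates the pressure
created at the wall, and (ii) an approximate monotonicity formula for the
kinetic energy per unit length of vortex line.
\end{abstract}

%%%-------------------------------------
\section{Introduction}\label{S.intro}

A viscous flow whose vortex lines are nearly parallel ought to behave like a
planar flow, and planar flows are regular. Constantin and Fefferman \cite{CF}
made this precise in $\R^3$: no singularity forms while the direction of the
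vorticity is Lipschitz in the region of high vorticity. Beir\~ao da Veiga and
Berselli \cite{BB1} lowered the requirement to H\"older continuity with
exponent $\frac12$. Both proofs use the vorticity equation. A solid wall
creates vorticity, at a rate set by the pressure, and this has blocked the
extension of the criterion to the no-slip boundary condition. Our purpose is
to make that extension.

Let $\Omg\subset\R^3$ be a bounded, connected domain with $C^\infty$ boundary
$\Gam$ and outward normal $n$. For fixed $\nu>0$ we consider
\begin{align}
\pa_t u+u\cdot\grad u+\grad p&=\nu\lap u \quad\mbox{in $\Omg$},\label{NS1}\\
\grad\cdot u&=0\quad\mbox{in $\Omg$},\label{NS2}\\
u&=0\quad\mbox{on $\Gam$}.\label{NS3}
\end{align}
We call $u$ a \emph{strong solution} on $[0,T)$ if it belongs to
$C([0,T'],H^1_0)\cap L^2(0,T';H^2)$ for each $T'<T$. Such a solution is smooth
on $\bOmg\times(0,T)$ and obeys the energy identity. It extends past a finite
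time $T$ if and only if its $H^1$ norm stays bounded (see \cite{Soh,Te}).
Write $\omega=\curl u$ and $\xi=\omega/|\omega|$. Our hypothesis is that, for
some constants $K$, $L$ and $\alpha$, and all $x,x'\in\Omg$ and $0<t<T$,
\begin{equation}\label{H}
|\xi(x,t)\times\xi(x',t)|\le L|x-x'|^\alpha
\quad\mbox{if $|\omega(x,t)|>K$ and $|\omega(x',t)|>K$.}
\end{equation}
This allows antiparallel vorticity, and it does not restrict how fast $\xi$
turns in time. Our main result is the following.

\begin{theorem}\label{T.main}
Let $u$ be a strong solution of \eqref{NS1}--\eqref{NS3} on $[0,T)$, where
$T<\infty$. If \eqref{H} holds with some $\alpha>\frac13$, then
\[
\sup_{0\le t<T}\int_\Omg|\grad u(t)|^2<\infty,
\]
and $u$ continues as a strong solution beyond $T$.
\end{theorem}

\begin{corollary}\label{C.weak}
Let $u$ be a Leray-Hopf weak solution on $(0,T)$ with divergence-free initial
data in $H^1_0$. If \eqref{H} holds almost everywhere with some
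$\alpha>\frac13$, then $u$ is a strong solution on $[0,T]$.
\end{corollary}

To see how the wall enters, we use the decomposition of the pressure due to
Liu, Liu and Pego \cite{LLP1}. Let $\PP$ be the Helmholtz projection in
$L^2(\Omg,\R^3)$. Then $p=\pe+\nu\ps(u)$, where the Euler pressure and the
Stokes pressure of a field $v\in H^2\cap H^1_0$ are given by
\begin{equation}\label{split}
\grad\pe=-(I-\PP)(u\cdot\grad u),\qquad
\grad\ps(v)=(I-\PP)(\lap v-\grad\grad\cdot v).
\end{equation}
The Stokes pressure is harmonic. Its only source is the vorticity at the wall:
\begin{equation}\label{psweak}
\int_\Omg\grad\ps(v)\cdot\grad q=\int_\Gam(\curl v)\cdot(n\times\grad q)
\quad\mbox{for all $q\in H^1(\Omg)$.}
\end{equation}
Theorem 1 of \cite{LLP1} states that for each $\eps>0$ there is $C$ such that
\begin{equation}\label{LLP}
\int_\Omg|\grad\ps(v)|^2\le\Big(\frac23+\eps\Big)\int_\Omg|\lap v|^2
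+C\int_\Omg|\grad v|^2
\end{equation}
for all $v\in H^2\cap H^1_0(\Omg,\R^3)$, \emph{whether or not $v$ is
divergence-free}. (In \cite{LLP2} the number $\frac23$ is improved to
$\frac12$. We need only that it is less than $1$.) In these terms the
enstrophy balance reads
\begin{equation}\label{enst}
\frac12\frac{d}{dt}\int_\Omg|\omega|^2
+\nu\int_\Omg\big(|\lap u|^2-|\grad\ps|^2\big)
=\int_\Omg(\omega\cdot\grad u)\cdot\omega-\int_\Omg(u\cdot\grad u)\cdot\grad\ps .
\end{equation}
By \eqref{LLP} the viscous terms are coercive. Alignment of the vorticity
weakens the first term on the right. But the last term is present even in
planar flow, where $\xi$ is constant up to sign, so one cannot expect
alignment to weaken it.

In the plane that term is controlled by the \emph{energy}. So we follow the
energy per unit length of vortex line, which in a ball of radius $R$ is
measured by $R^{-1}\int_{B_R}|u|^2$. For a planar flow this quantity increases
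with $R$. We show that under \eqref{H} it nearly does so, and we exploit this
by shrinking the ball as time advances. If the ball is halved once in each
period $\tau$, the relative error is about $R\tau^{-(1-\alpha)/2}$. During the
same period energy flows into the ball. If the energy per unit length is $M$,
the relative gain is about $(M\tau)^{1/2}/R$. At the start we know only that
$M$ is $O(1/R)$. Both errors are then small if
\[
R^{2/(1-\alpha)}\ll\tau\ll R^3,
\]
and such $\tau$ exist when $\alpha>\frac13$.

The delicate part of the inflow is the work done by the Stokes pressure, which
is nonlocal and is not bounded by the energy dissipation at a given instant.
Here \eqref{LLP} is the main tool. Since it needs no divergence constraint, it
can be applied to the velocity multiplied by a weight. Since its leading
constant is less than $1$, the resulting commutators can be absorbed. Thus the
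Stokes flow is a controlled perturbation of the heat flow in weighted spaces,
uniformly in the scale of the weight. From this we obtain an $L^1$ bound for
the wall vorticity, and \eqref{psweak} converts it to a bound for the work.

The problem has a substantial history. The $\frac12$-H\"older criterion is
known under boundary conditions of slip type \cite{BdV1,BB2} and in the
interior \cite{Gr}. Beir\~ao da Veiga \cite{BdV2} showed that under the
no-slip condition the stretching term in \eqref{enst} can be estimated as in
the whole space. He left the criterion itself as an open problem, the obstacle
being the boundary integral produced by viscosity and adherence. The closest
results for no-slip walls that we know are those of Giga, Hsu and Maekawa
\cite{GHM} and of Barker and Prange \cite{BP}, both in the half-space. They
require only uniform continuity of $\xi$, as Giga and Miura \cite{GM} did in
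$\R^3$, but they assume in addition a scale-invariant (type I) bound on the
solution. Without such a bound, the no-slip case has to our knowledge been
open even for $\alpha=1$. In Theorem~\ref{T.typeI} below a scale-invariant
bound is \emph{derived} from \eqref{H}. Away from walls, Lei, Ren and Tian
\cite{LRT} have proved regularity with no rate assumption when the large
vorticity stays in a double cone. So the interest of Theorem~\ref{T.main} lies
at the boundary.

Several devices that we use have antecedents. Chae and Wolf \cite{CW}
exploited near two-dimensionality in the local energy inequality, by means of
a weight adapted to one fixed direction. Short-time estimates of local energy
go back to Lemari\'e-Rieusset \cite{LR}, and were obtained in the half-space
by Maekawa, Miura and Prange \cite{MMP}. Conjugating a semigroup by weights is
the method of Davies \cite{Da}. Weighted resolvent bounds for the Stokes
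operator are known by other means \cite{Fr}, and we claim no novelty for the
one derived here from \eqref{LLP}. Mollifying at an optimized scale, as in
section~\ref{S.fixed}, is familiar from \cite{CET}.

Section~\ref{S.weight} contains the weighted estimates, which concern only the
linear problem. In section~\ref{S.fixed} we compare energies in concentric
balls at a fixed time, and in section~\ref{S.flux} we estimate the energy flux.
These are combined in section~\ref{S.scale} to give scale-invariant bounds. In
section~\ref{S.proof} we improve the bound on the energy to smallness and
prove Theorem~\ref{T.main}.

%%%-------------------------------------
\section{Weighted estimates for the Stokes pressure}\label{S.weight}

\subsection{Notation}

By rescaling we take $\nu=1$. We write $\|\cdot\|_S$ for the $L^2$ norm on a
set $S$, using surface measure when $S=\Gam$, and omit the subscript for
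$S=\Omg$. We put $d(x)=\mathop{\rm dist}(x,\Gam)$. The notation $X\lesssim Y$
means $X\le CY$, and in this section $C$ depends only on $\Omg$. The Stokes
operator $A=-\PP\lap$ is defined on the divergence-free fields in
$H^2\cap H^1_0$, where by \eqref{split} it equals $-\lap+\grad\ps$.

We use three standard facts. First, for $V\in H^2\cap H^1_0$ we have
$\|V\|_{H^2}\lesssim\|\lap V\|$, and hence
\begin{equation}\label{interp}
\|\grad V\|^2\le\|V\|\,\|\lap V\|,\qquad
\|V\|_{L^\infty}+\|\grad V\|_\Gam\lesssim\|V\|^{1/4}\|\lap V\|^{3/4}.
\end{equation}
Second, the symmetric Neumann function $\NN(x,x')$ of $\Omg$ satisfies
\cite{Sol}
\begin{equation}\label{green}
|\grad_x\NN|+|\grad_{x'}\NN|\lesssim|x-x'|^{-2},\qquad
|\grad_x\grad_{x'}\NN|\lesssim|x-x'|^{-3}.
\end{equation}
Off the diagonal, $\grad_x\grad_{x'}\NN$ is the kernel of $I-\PP$. Third, the
operator with kernel $|x-x'|^{-2}{\bf 1}_{|x-x'|\le r}$ satisfies
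\begin{equation}\label{schur}
\mbox{norm from $L^2(\Gam)$ to $L^2(\Omg)$}\ \lesssim\ r^{1/2},
\end{equation}
and its adjoint has the same norm. Indeed, by Schur's test the part with
$|x-x'|\approx s$ has norm $O(s^{1/2})$, and one sums over dyadic $s\le r$.

For $z\in\R^3$ and $0<\eta\le1$ we use the weight
\begin{equation}\label{weight}
w_{z,\eta}(x)=\big(1+|x-z|^2/\eta^2\big)^{-5/8}.
\end{equation}
Throughout this section $h$ stands for either $w_{z,\eta}$ or $1/w_{z,\eta}$.
Then $|\grad h|\lesssim h/(\eta+|x-z|)$ and $|\grad^2h|\lesssim h/\eta^2$. Put
$r_j=2^j\eta$, $S_0=B_\eta(z)$, and $S_j=B_{r_j}(z)\setminus B_{r_{j-1}}(z)$
for $j\ge1$. Then
\begin{equation}\label{ratio}
h(x)/h(x')\lesssim2^{5|j-k|/4}\quad\mbox{for $x\in S_j$, $x'\in S_k$.}
\end{equation}

\subsection{Statement of results}

All constants below are independent of the center and scale of the weight.

\begin{theorem}\label{T.weight}
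(i) There is $C$ such that for all $v\in H^2\cap H^1_0(\Omg,\R^3)$,
\begin{equation}\label{wLLP}
\|h\grad\ps(v)\|\le\tfrac78\|\lap(hv)\|+C\eta^{-2}\|hv\|.
\end{equation}
(ii) If $f\in L^2(\Omg,\R^3)$, $0<t\le\eta^2$ and $v=e^{-tA}\PP f$, then
\begin{equation}\label{wsemi}
\|hv\|_{L^\infty}+\|h\grad v\|_\Gam\lesssim t^{-3/4}\|hf\|.
\end{equation}
\end{theorem}

The next result bounds the wall vorticity produced by a force that is
controlled only in $L^1$. Its singularity in $t$ is integrable.

\begin{theorem}\label{T.wall}
Let $y\in\R^3$, $0<R\le1$, $w=w_{y,R}$ and $0<\eps\le\frac14$. Then for
$0<t\le R^2$ and $f\in L^2(\Omg,\R^3)$,
\begin{equation}\label{wall}
\int_\Gam|\grad e^{-tA}\PP f|\,w\lesssim
t^{-1+\eps/2}\int_\Omg|f|\,w\,\big(d^{-\eps}+R^{-\eps}\big).
\end{equation}
\end{theorem}

\subsection{Proof of Theorem~\ref{T.weight}}

We begin with a variant of an observation of Stein \cite{St}. Let $\PP_0$
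denote the Helmholtz projection in $L^2(\R^3,\R^3)$.

\begin{lemma}\label{L.proj}
We have $\|h\PP f\|\lesssim\|hf\|$ and
$\|h\PP_0f\|_{\R^3}\lesssim\|hf\|_{\R^3}$.
\end{lemma}

\pf Both projections are bounded on $L^2$, with kernels $O(|x-x'|^{-3})$ off
the diagonal. Estimating Hilbert-Schmidt norms when $|j-k|\ge2$, we find that
the block from $S_k$ to $S_j$ has norm $O(2^{-3|j-k|/2})$. By \eqref{ratio}
the weighted block has norm $O(2^{-|j-k|/4})$, which is summable.
$\square$

\medskip
We prove part (i). By \eqref{psweak}, up to an additive constant,
\[
\ps(v)(x)=\int_\Gam(\curl v)(x')\cdot\big(n\times\grad_{x'}\NN(x,x')\big)\,dS(x').
\]
Put $V=hv$. On $\Gam$ we have $\curl V=h\,\curl v$, since $v$ vanishes there.
So $h\grad\ps(v)-\grad\ps(V)$ is obtained from $(\curl V)|_\Gam$ by an
integral operator whose kernel is bounded by
\[
C|x-x'|^{-3}\,\big|h(x)/h(x')-1\big|.
\]
Consider its block from $\Gam\cap S_k$ to $\Omg\cap S_j$. If $|j-k|\le1$, the
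kernel is $O(r_k^{-1}|x-x'|^{-2})$, and the norm is $O(r_k^{-1/2})$ by
\eqref{schur}. If $|j-k|\ge2$, then by \eqref{ratio} the Hilbert-Schmidt norm
is at most
\[
C\max(r_j,r_k)^{-3}\,r_j^{3/2}\,r_k\,2^{5|j-k|/4}=Cr_k^{-1/2}2^{-|j-k|/4}.
\]
Summing the blocks and using \eqref{interp}, we get
\begin{equation}\label{comm}
\|h\grad\ps(v)-\grad\ps(V)\|\lesssim\eta^{-1/2}\|\grad V\|_\Gam
\lesssim\big(\eta^{-2}\|V\|\big)^{1/4}\|\lap V\|^{3/4}.
\end{equation}
The field $V$ is in general not divergence-free, but \eqref{LLP} applies to it
and gives $\|\grad\ps(V)\|\le\frac56\|\lap V\|+C\|\grad V\|$. Now
\eqref{wLLP} follows from \eqref{interp}, \eqref{comm} and Young's inequality.

For part (ii), let $g=\PP g$, ${\rm Re}\,\lambda\ge0$, $v=(\lambda+A)^{-1}g$
and $V=hv$. (The estimates above extend to complex fields.) Then
\[
(\lambda-\lap)V=hg-h\grad\ps(v)-2\grad h\cdot\grad v-(\lap h)v .
\]
The last two terms have norm $O(\eta^{-1}\|\grad V\|+\eta^{-2}\|V\|)$. So by
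\eqref{wLLP} and \eqref{interp} there is $C_0$ such that
\[
\|(\lambda-\lap)V\|\le\|hg\|+\tfrac9{10}\|\lap V\|+C_0\eta^{-2}\|V\|.
\]
Because ${\rm Re}\,\lambda\ge0$, the left side is at least
$\max(\|\lap V\|,|\lambda|\,\|V\|)$, hence at least
$\frac{19}{20}\|\lap V\|+\frac1{20}|\lambda|\,\|V\|$. Thus
\begin{equation}\label{resolv}
|\lambda|\,\|hv\|+\|\lap(hv)\|\le40\|hg\|\quad
\mbox{if ${\rm Re}\,\lambda\ge\lambda_0:=40C_0\eta^{-2}$.}
\end{equation}
Give the range of $\PP$ the norm $\|h\,\cdot\,\|$. By \eqref{resolv}, the
resolvent of $A+\lambda_0$ is bounded by $40/|\lambda|$ in the right
half-plane. Hence $e^{-t(A+\lambda_0)}$ and
$t(A+\lambda_0)e^{-t(A+\lambda_0)}$ are bounded by an absolute constant
\cite[section 2.5]{Pa}. For $t\le\eta^2$ the product $\lambda_0t$ is bounded.
So Lemma~\ref{L.proj} and \eqref{resolv} with $\lambda=\lambda_0$ show that
$v=e^{-tA}\PP f$ satisfies
\[
\|hv\|+t\|\lap(hv)\|\lesssim\|hf\|.
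\]
Since $h\grad v=\grad(hv)$ on $\Gam$, \eqref{wsemi} follows from
\eqref{interp}. $\square$

\subsection{Proof of Theorem~\ref{T.wall}}

Put $\eta=\sqrt t\le R$. Fix $z\in\Omg$ and $i\in\{1,2,3\}$. By \eqref{wsemi}
with $h=w_{z,\eta}$, the functional $f\mapsto(e^{-tA/2}\PP f)_i(z)$ is the
inner product with a field $k_{z,i}$ such that
$\|k_{z,i}/w_{z,\eta}\|\lesssim\eta^{-3/2}$. As $e^{-tA/2}\PP$ is symmetric,
$e^{-tA/2}\PP f=\sum_i\int_\Omg f_i(z)k_{z,i}\,dz$. Therefore
\[
e^{-tA}\PP f=\sum_i\int_\Omg f_i(z)\,v_{z,i}\,dz,\qquad
v_{z,i}=e^{-tA/2}\PP k_{z,i}.
\]
Now \eqref{wsemi} with $h=1/w_{z,\eta}$ gives
$\|\grad v_{z,i}/w_{z,\eta}\|_\Gam\lesssim\eta^{-3}$, so
\begin{equation}\label{wall1}
\int_\Gam|\grad v_{z,i}|\,w\lesssim\eta^{-3}\|w\,w_{z,\eta}\|_\Gam .
\end{equation}
Let $s=R+|z-y|$, so that $w(z)\approx(R/s)^{5/4}$. Where $|x-z|\le s/2$ we have
$w(x)\lesssim w(z)$, and where $|x-z|>s/2$ we have
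$w_{z,\eta}(x)\lesssim(\eta/s)^{5/4}$. The area of $\Gam$ inside any ball of
radius $r$ is $O(r^2)$. Hence
$\|w_{z,\eta}\|^2_\Gam\lesssim\eta^2(1+d(z)/\eta)^{-1/2}$ and
$\|w\|_\Gam^2\lesssim R^2$. It follows that
\begin{align*}
\|w\,w_{z,\eta}\|_\Gam
&\lesssim\eta\,w(z)\Big((1+d(z)/\eta)^{-1/4}+(\eta/R)^{1/4}\Big)\\
&\le\eta^{1+\eps}w(z)\big(d(z)^{-\eps}+R^{-\eps}\big).
\end{align*}
Insert this in \eqref{wall1}, multiply by $|f_i(z)|$ and integrate in $z$.
$\square$

%%%-------------------------------------
\section{Energy per unit length at a fixed time}\label{S.fixed}

\subsection{Notation and statement of results}

From now on $u$ is as in Theorem~\ref{T.main}. Since $\Omg$ is bounded, we may
assume $\frac13<\alpha\le\frac12$. Implied constants may now also depend on
$\alpha$, $K$ and $L$. We extend $u$ and $\omega$ by zero. By \eqref{NS3},
$u(t)$ is then a Lipschitz, divergence-free field on $\R^3$ whose curl is
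$\omega(t)$. Integrals with no indicated domain are over $\R^3$.

Fix a smooth, radial, nonincreasing function $\varphi$ supported in $B_1$,
with $\varphi=1$ on $B_{1/2}$. For $y\in\bOmg$ and $0<R\le1$ put
\begin{equation}\label{ED}
\EE(y,R)=\frac1R\int|u|^2\varphi\Big(\frac{x-y}R\Big),\qquad
\DD(y,R)=\frac1R\int|\grad u|^2\varphi\Big(\frac{x-y}R\Big).
\end{equation}
To account for nonlocal effects we also use
\begin{equation}\label{UGY}
U^2=\frac1R\int|u|^2w_{y,R},\qquad G^2=\frac1R\int|\grad u|^2w_{y,R},\qquad
Y=RU^\alpha G^{1-\alpha}.
\end{equation}
In this section $t\in(0,T)$ is fixed, and all balls are centered at $y$.

\begin{theorem}\label{T.fixed}
There is $R_*\in(0,1]$, depending only on $\Omg$, $\alpha$, $K$ and $L$, such
that for $0<r\le R\le R_*$,
\begin{align}
\EE(y,r)&\le\EE(y,R)+C\big(UY+Y^2+R^\alpha(1+U^2)\big),\label{mono}\\
r^{-1}\|u\|_{B_r}^2&\lesssim1+U^2+Y^2.\label{morrey}
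\end{align}
\end{theorem}

It is essential that $\EE(y,R)$ has coefficient exactly $1$ in \eqref{mono},
because we shall iterate this estimate infinitely often.

\subsection{The local axis of the flow}

The hypothesis \eqref{H} is used only through the next lemma.

\begin{lemma}\label{L.axis}
For each $y\in\bOmg$ there are a unit vector $e$ and vector fields $a$, $g$ on
$\R^3$ such that $a(y)=0$ and
\begin{equation}\label{axis}
\omega\times e=\omega\times a+g,\qquad
|a(x)-a(x')|\lesssim|x-x'|^\alpha,\qquad|g|\lesssim{\bf 1}_\Omg .
\end{equation}
Moreover, the derivative $\pa_eu=e\cdot\grad u$ equals $\PP_0(\omega\times e)$,
and
\begin{equation}\label{axial}
\|\pa_eu\|_{B_R}^2\lesssim R^{1+2\alpha}G^2+1\qquad(0<R\le1).
\end{equation}
\end{lemma}

\pf Let $\Sigma$ be the compact subset of $\bOmg$ where $|\omega|\ge K+1$. If
it is empty, take any $e$ and $a=0$. Otherwise let $x_*$ be a point of $\Sigma$
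nearest to $y$, and put $e=\xi(x_*)$. On $\Sigma$ define $a=e-\xi\xi^te$, so
that $\omega\times a=\omega\times e$ there. The matrix
$\xi\xi^t(x)-\xi\xi^t(x')$ has norm $|\xi(x)\times\xi(x')|$, so by \eqref{H},
$a$ is H\"older continuous on $\Sigma$ with constant $L$. Also $a(x_*)=0$, and
$|x-x_*|\le2|x-y|$ for $x\in\Sigma$. Thus setting $a(y)=0$ gives a H\"older
function on $\Sigma\cup\{y\}$, with constant at most $2L$. Extend each
component to $\R^3$ with the same constant. Then $g=\omega\times(e-a)$ vanishes
on $\Sigma$ and outside $\bOmg$, and it is bounded elsewhere.

The identity $\pa_eu=\grad(u\cdot e)+\omega\times e$ gives
$\pa_eu=\PP_0(\omega\times e)$, since $\pa_eu$ is divergence-free. With
$w=w_{y,R}$ we have $w^2|x-y|^{2\alpha}\lesssim R^{2\alpha}w$. So
Lemma~\ref{L.proj} and \eqref{axis} yield
\[
\|w\,\pa_eu\|_{\R^3}^2\lesssim\int w^2|x-y|^{2\alpha}|\omega|^2+1
\lesssim R^{1+2\alpha}G^2+1.\qquad\square
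\]

\subsection{Proof of Theorem~\ref{T.fixed}}

Take $y=0$. We may assume $u\ne0$. Put
\[
m=U^2+\sup_{0<r\le R}\EE(0,r),
\]
which is finite since $u$ is bounded. Note $\|u\|_{B_r}^2\lesssim rm$ for
$r\le R$.

Let $\psi(x)=(x\cdot e)\varphi(x)$ and $\psi_r(x)=\psi(x/r)$. Since $\varphi$
is radial and nonincreasing, the part of $x\cdot\grad\varphi$ transverse to $e$
is nonpositive. That is, $\varphi+x\cdot\grad\varphi\le\pa_e\psi$.
Differentiating \eqref{ED}, we find
\begin{equation}\label{dr}
r\,\pa_r\EE(0,r)\ge-\int|u|^2\pa_e\psi_r=2\int\psi_ru\cdot\pa_eu .
\end{equation}

\noindent{\bf Claim 1:} For $0<\ell\le r$,
\begin{equation}\label{claim1}
\Big|\int\psi_ru\cdot\pa_eu\Big|\lesssim\|u\|_{B_r}\Big(1+\sum_{j\ge0}2^{-3j/2}
\big(\ell^\alpha\|\grad u\|_{B_{2^jr}}+\ell^{\alpha-1}\|u\|_{B_{2^jr}}\big)\Big).
\end{equation}

\noindent{\bf Proof of claim 1:} Put $X=\|u\|_{B_r}$. Write
$v=\PP_0(\psi_ru)=\psi_ru-\grad\chi$, where $\chi$ is the Newtonian potential
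with $\lap\chi=\grad\cdot(\psi_ru)=u\cdot\grad\psi_r$. Let $S_j$ be the shells
of section~\ref{S.weight} with center $0$ and $\eta=r$. Then
\begin{equation}\label{chi}
\|v\|_{S_j}+\|\grad\chi\|_{S_j}+2^jr\|\grad^2\chi\|_{S_j}\lesssim2^{-3j/2}X .
\end{equation}
For $j\le1$ this follows from $\|\grad\chi\|_{\R^3}\lesssim X$ and
$\|\grad^2\chi\|_{\R^3}=\|\lap\chi\|_{\R^3}\lesssim X/r$. For $j\ge2$ it follows
from $|\grad\chi|+|x|\,|\grad^2\chi|\lesssim|x|^{-3}r^{3/2}X$.

Let $a_\ell$ be a mollification of $a$ at scale $\ell$. Then
$|a-a_\ell|\lesssim\ell^\alpha$ and $|\grad a_\ell|\lesssim\ell^{\alpha-1}$.
On $S_j$ we have $|a_\ell|\lesssim(2^jr)^\alpha\le2^jr\,\ell^{\alpha-1}$. By
Lemma~\ref{L.axis},
\begin{align*}
\int\psi_ru\cdot\pa_eu=\int v\cdot(\omega\times e)
&=\int v\cdot g+\int v\cdot\big(\omega\times(a-a_\ell)\big)\\
&\quad+\int\psi_ra_\ell\cdot(u\times\omega)
-\int\omega\cdot(a_\ell\times\grad\chi).
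\end{align*}
The first term on the right is $O(X)$. By \eqref{chi}, the second is bounded
by the terms in \eqref{claim1} that contain $\ell^\alpha$. In the third we use
$u\times\omega=\frac12\grad|u|^2-\grad\cdot(u\otimes u)$ and integrate by parts,
obtaining the bound
$C\int|u|^2|\grad(\psi_ra_\ell)|\lesssim\ell^{\alpha-1}X^2$. The last integral
equals $\int u\cdot\curl(a_\ell\times\grad\chi)$. By \eqref{chi}, the curl here
has norm $O(\ell^{\alpha-1}2^{-3j/2}X)$ on $S_j$. This proves the claim.

\medskip
Now let $r\le R$. By \eqref{weight} and \eqref{UGY},
\begin{align*}
\|\grad u\|_{B_{2^jr}}&\lesssim2^{5j/8}R^{1/2}G,\\
\|u\|_{B_{2^jr}}&\lesssim\min\big(2^{5j/8}R^{1/2}U,\ 2^{5j/8}(rm)^{1/2}\big).
\end{align*}
To check the last alternative when $2^jr>R$, note that then
$\|u\|^2_{B_{2^jr}}\lesssim(2^jr/R)^{5/4}RU^2\le2^{5j/4}rU^2$. We choose
$\ell=\min(r,U/G)$ in \eqref{claim1}. We use the first bound on
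$\|u\|_{B_{2^jr}}$ if $\ell=U/G$, and the second if $\ell=r$. The result is
\[
\Big|\int\psi_ru\cdot\pa_eu\Big|\lesssim
(rm)^{1/2}\big(1+R^{1/2}U^\alpha G^{1-\alpha}\big)+r^\alpha m .
\]
Integrating \eqref{dr} against $dr/r$, we obtain for all $r\le R$
\begin{equation}\label{mono0}
\EE(0,r)\le\EE(0,R)+Cm^{1/2}(R^{1/2}+Y)+CR^\alpha m .
\end{equation}
Take the supremum over $r$ and use $\EE(0,R)\lesssim U^2$. If $R_*$ is small,
the terms with $m$ on the right can be absorbed, so that
$m\lesssim U^2+R+Y^2$. This gives \eqref{morrey}. Inserting it in
\eqref{mono0} and using $\alpha\le\frac12$ gives \eqref{mono}. $\square$

%%%-------------------------------------
\section{Analysis of the energy flux}\label{S.flux}

Let $J\subset(0,T)$ be a compact interval and let $1\le M\le N$. We consider
the bounds
\begin{equation}\label{ctrl}
\sup_{t\in J}\|u\|^2_{B_\rho(y)}\le M\rho,\qquad
\int_J\|\grad u\|^2_{B_\rho(y)}\,dt\le N\rho\qquad\mbox{for all $\rho\ge R$.}
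\end{equation}
Since $w_{y,R}$ decays with exponent $\frac54>1$, summation over dyadic shells
shows that they imply
\begin{equation}\label{ctrl2}
\sup_JU^2\lesssim M,\qquad\int_JG^2\,dt\lesssim N .
\end{equation}
From here on, constants may depend on a parameter $\eps\in(0,\frac1{12}]$,
which is fixed in section~\ref{S.scale}.

\begin{theorem}\label{T.flux}
Let $y\in\bOmg$, $R\le R_*$ and $R^{2/(1-\alpha)}\le\tau\le R^2$, and put
$\Lambda=R/\sqrt\tau$. Suppose $|J|\le\tau$ and \eqref{ctrl} holds. Then for
$t_0\le t_1$ in $J$, the functions $\EE=\EE(y,R)$ and $\DD=\DD(y,R)$ satisfy
\begin{equation}\label{flux}
\EE(t_1)+2\int_{t_0}^{t_1}\DD\,dt\le\EE(t_0)+CM\Lambda^{-1/2}
+CM^{3/2}\Lambda^{\eps-1}(N/M)^{11/12}.
\end{equation}
\end{theorem}

\pf Put $w=w_{y,R}$ and $\Phi=R^{-1}\varphi((x-y)/R)$. Define $q$ at each time
by $\grad q=(I-\PP)(\Phi u)$. Then $\lap q=u\cdot\grad\Phi$ in $\Omg$, and
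$n\cdot\grad q=0$ on $\Gam$. Dotting \eqref{NS1} with $2\Phi u$ gives
\[
\frac{d\EE}{dt}+2\DD=\int_\Omg|u|^2\lap\Phi+\int_\Omg(|u|^2+2p)\lap q .
\]
Integrate the last term by parts, and use \eqref{split} and \eqref{psweak} for
the two parts of the pressure. This yields
\begin{equation}\label{flux0}
\frac{d\EE}{dt}+2\DD\lesssim R^{-2}U^2+\int_\Omg|u|\,|\grad u|\,|\grad q|
+\int_\Gam|\omega|\,|\grad q| .
\end{equation}
The first term on the right has time integral $O(M\Lambda^{-2})$.

Define $Z(t)=(1+\tau G^2/M)^{1/2}$. By \eqref{ctrl2} and the assumptions on
$\tau$,
\begin{equation}\label{Z}
G+\frac UR\lesssim\Big(\frac M\tau\Big)^{1/2}Z,\qquad
Y\lesssim M^{1/2}Z^{1-\alpha},\qquad
\frac1\tau\int_JZ^2\,dt\lesssim\frac NM .
\end{equation}

\noindent{\bf Claim 2:} At each time in $J$,
\begin{equation}\label{claim2}
|\grad q|\lesssim R^{-2}M^{1/2}\Lambda^\eps Z^{1-\alpha+\eps}\,w
\quad\mbox{in $\bOmg$},\qquad
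\|\grad q/w\|_\Gam\lesssim R^{-1}M^{1/2}.
\end{equation}

\noindent{\bf Proof of claim 2:} For $|x-y|\ge2R$, the kernel bound for
$I-\PP$ gives
\[
|\grad q(x)|\lesssim|x-y|^{-3}R^{-1}\int_{B_R(y)}|u|
\lesssim R^{-2}U\,(R/|x-y|)^3 .
\]
This is sufficient for both estimates in that region. For $x\in\bOmg$ with
$|x-y|\le2R$, \eqref{green} gives
\begin{equation}\label{qnear}
|\grad q(x)|\lesssim R^{-2}\int_{B_R(y)}\frac{|u(x')|}{|x-x'|^2}\,dx'
\lesssim R^{-2}\sum_{r}r^{-1/2}\|u\|_{B_r(x)\cap B_R(y)},
\end{equation}
where $r$ runs over $4R,2R,R,R/2,\ldots$. The first inequality, together with
\eqref{schur}, completes the bound on $\Gam$.

We estimate the terms of the sum in two ways. The quantities $U$, $G$ and $Y$
change only by bounded factors when the center is moved from $y$ to $x$. So by
\eqref{morrey} and \eqref{Z}, each term is $O(M^{1/2}Z^{1-\alpha})$. On the
other hand, by the H\"older and Sobolev inequalities each term is at most
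\[
Cr^{1/2}\|u\|_{L^6(B_R(y))}\lesssim(rR)^{1/2}(G+U/R)
\lesssim(r/R)^{1/2}M^{1/2}\Lambda Z .
\]
The geometric mean of these two bounds, with weights $1-\eps$ and $\eps$, is
summable in $r$. Since $Z\ge1$, the claim follows.

\medskip
By \eqref{claim2} and \eqref{Z}, the second term on the right of
\eqref{flux0} is at most
\[
CR^{-2}M^{1/2}\Lambda^\eps Z^{1-\alpha+\eps}\,RUG
\lesssim M^{3/2}\Lambda^{\eps-1}\,\tau^{-1}Z^{2-\alpha+\eps}.
\]
We have $2-\alpha+2\eps\le\frac{11}6$. So by H\"older's inequality its time
integral is bounded by the last term in \eqref{flux}.

It remains to treat the work of the Stokes pressure, which is the boundary
term in \eqref{flux0}. By Duhamel's formula $u=u_1+u_2$, where
\[
u_1(t)=e^{-(t-t_0)A}u(t_0),\qquad
u_2(t)=-\int_{t_0}^te^{-(t-s)A}\PP(u\cdot\grad u)(s)\,ds .
\]
Theorem~\ref{T.weight}(ii) with $h=w$ gives
$\|w\grad u_1\|_\Gam\lesssim(t-t_0)^{-3/4}(MR)^{1/2}$. With \eqref{claim2} we
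deduce
\begin{equation}\label{u1}
\int_{t_0}^{t_1}\!\!\int_\Gam|\grad u_1|\,|\grad q|
\lesssim M\tau^{1/4}R^{-1/2}=M\Lambda^{-1/2}.
\end{equation}
For $u_2$ we use Theorem~\ref{T.wall}. Hardy's inequality gives
\[
\|w^{1/2}u/d\|\lesssim\|\grad(w^{1/2}u)\|\lesssim R^{1/2}(G+U/R).
\]
Hence by H\"older's inequality and \eqref{Z},
\[
\int_\Omg|u|\,|\grad u|\,w\,(d^{-\eps}+R^{-\eps})
\lesssim RU^{1-\eps}(G+U/R)^\eps G
\lesssim RM\tau^{-(1+\eps)/2}Z^{1+\eps}.
\]
Combining this with \eqref{wall} and \eqref{claim2}, we find
\begin{equation}\label{u2}
\int_{t_0}^{t_1}\!\!\int_\Gam|\grad u_2|\,|\grad q|\lesssim
\frac{M^{3/2}\Lambda^\eps}{R\,\tau^{(1+\eps)/2}}
\int_{t_0}^{t_1}\!\!\int_{t_0}^t
\frac{Z(t)^{1-\alpha+\eps}Z(s)^{1+\eps}}{(t-s)^{1-\eps/2}}\,ds\,dt .
\end{equation}
The kernel has $L^1$ norm $O(\tau^{\eps/2})$, and the exponents of $Z$ add up to
at most $\frac{11}6$. By the inequalities of Young and H\"older and by
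\eqref{Z}, the double integral is $O(\tau^{1+\eps/2}(N/M)^{11/12})$. So
\eqref{u2} is also bounded by the last term in \eqref{flux}. $\square$

%%%-------------------------------------
\section{Scale-invariant bounds}\label{S.scale}

\subsection{Shrinking the ball}

Fix $y\in\bOmg$, a terminal time $T'<T$, and an exponent $\kappa$ with
$2<\kappa<2/(1-\alpha)$. Constants may now depend on $\kappa$. Let $R_0\le R_*$
be so small that $2R_0^\kappa\le R_0^2$ and $2R_0^\kappa<T'$. For $j\ge0$ put
\begin{gather*}
R_j=2^{-j}R_0,\qquad\tau_j=R_j^\kappa,\qquad
\EE_j=\EE(y,R_j),\qquad\DD_j=\DD(y,R_j),\\
J_j=[T'-2\tau_j,T'],\qquad I_j=[T'-2\tau_j,T'-\tau_j].
\end{gather*}
Since $\kappa>2$, the interval $J_{j+1}$ lies in $[T'-\tau_j/2,T']$.

\begin{lemma}\label{L.step}
Suppose \eqref{ctrl} holds with $R=R_j$, $J=J_j$ and $N=M$. Given $t_j\in I_j$,
there is $t_{j+1}\in I_{j+1}$ such that
\begin{align}
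\EE_j(t)+2\int_{t_j}^t\DD_j&\le\EE_j(t_j)+\delta_j\qquad(t_j\le t\le T'),
\label{step1}\\
\EE_{j+1}(t_{j+1})+2\int_{t_j}^{t_{j+1}}\DD_j&\le\EE_j(t_j)+2\delta_j ,
\label{step2}
\end{align}
where
\begin{equation}\label{delta}
\delta_j=C\big(MR_j^\sigma+M^{3/2}R_j^{(\kappa/2-1)(1-\eps)}\big)
\end{equation}
and $\sigma=\min\big(\alpha,\frac14(\kappa-2),1-\frac12\kappa(1-\alpha)\big)>0$.
\end{lemma}

\pf Theorem~\ref{T.flux} with $\tau=2\tau_j$ gives \eqref{step1}, since then
$\Lambda\approx R_j^{1-\kappa/2}$. By \eqref{ctrl2} we can choose
$t_{j+1}\in I_{j+1}$ at which $G^2\lesssim M/\tau_j$, with $G$ taken at scale
$R_j$. At that time $Y\lesssim M^{1/2}R_j^{1-\kappa(1-\alpha)/2}$. So
\eqref{mono} gives $\EE_{j+1}(t_{j+1})\le\EE_j(t_{j+1})+\delta_j$, and
\eqref{step2} follows. $\square$

\medskip
The ball is halved at a single instant, and the axis $e$ is chosen afresh at
that instant. This is why we need no information on how $\xi$ varies in time.

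\subsection{From the energy identity to a type I bound}

\begin{theorem}\label{T.typeI}
There is $M_1\ge1$ such that for all $y\in\bOmg$ and $\rho>0$, and all compact
intervals $J\subset[T/2,T)$ with $|J|\le\rho^2$,
\begin{equation}\label{typeI}
\sup_{t\in J}\|u\|^2_{B_\rho(y)}\le M_1\rho,\qquad
\int_J\|\grad u\|^2_{B_\rho(y)}\,dt\le M_1\rho .
\end{equation}
\end{theorem}

\pf Let $E=\max(1,\|u(0)\|^2)$, so that
$\|u(t)\|^2+2\int_0^t\|\grad u\|^2\le E$. Because $\alpha>\frac13$, we can fix
$\kappa$ and then $\eps\in(0,\frac1{12}]$ such that
\begin{equation}\label{kappa}
3<\kappa<\frac2{1-\alpha},\qquad
\Big(\frac\kappa2-1\Big)(1-\eps)>\frac12 .
\end{equation}
Put $M_0=E/R_0$ and $M=8M_0$. Since $M\le8E/R_j$, \eqref{delta} and
\eqref{kappa} give $\delta_j\le CE^{1/2}M_0R_j^{\sigma'}$ for some $\sigma'>0$.
We fix $R_0$ so small that $2\sum_j\delta_j\le M_0$ and $2\tau_0<T/2$.

Let $y\in\bOmg$ and $T'\in[T/2,T)$, and pick any $t_0\in I_0$. Note
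$\EE_0(t_0)\le M_0$. We show by induction that Lemma~\ref{L.step} applies for
every $j$. Suppose it has been applied for all $i<j$. Then \eqref{step1} and
\eqref{step2} yield
\begin{equation}\label{ind}
\sup_{t_i\le t\le T'}\EE_i(t)\le2M_0,\qquad\int_{t_i}^{T'}\DD_i\le M_0
\qquad(i<j).
\end{equation}
We must check \eqref{ctrl} on $J_j$ for $\rho\ge R_j$. For $\rho\ge R_0/2$ it
follows from the energy identity. For $R_j\le\rho<R_0/2$, choose $i<j$ with
$R_i/4\le\rho\le R_i/2$. Then $\varphi((x-y)/R_i)=1$ on $B_\rho(y)$ and
$J_j\subset[t_i,T']$, so \eqref{ctrl} follows from \eqref{ind}. This completes
the induction. In particular $\|u(T')\|^2_{B_\rho(y)}\le M\rho$ for all
$\rho>0$, which is the first bound in \eqref{typeI}.

For the second, fix $J\subset[T/2,T)$ of positive length. Let $N$ be the larger
of $M$ and the supremum of $\rho^{-1}\int_J\|\grad u\|^2_{B_\rho(y)}$ over all
$y\in\bOmg$ and $\rho\ge|J|^{1/2}$. This is finite by the energy identity.
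Radii $\rho\ge R_*/2$ contribute at most $E/R_*$. For smaller radii we apply
Theorem~\ref{T.flux} with $R=2\rho$ and $\tau=R^2$. Altogether
\[
N\lesssim M+E/R_*+M^{3/2}(N/M)^{11/12}.
\]
This bounds $N$ independently of $J$. $\square$

%%%-------------------------------------
\section{Regularity}\label{S.proof}

\subsection{Smallness of the energy per unit length}

The total dissipation along a chain of shrinking balls is finite, so it is
small at some scale. At that scale the flow is nearly planar, and we can apply
the two-dimensional Poincar\'e inequality.

\begin{lemma}\label{L.small}
For each $\gamma>0$ there is $\rho_0>0$ such that
\begin{equation}\label{small}
\|u(t)\|^2_{B_\rho(y)}\le\gamma\rho
\end{equation}
for all $y\in\bOmg$, $0<\rho\le\rho_0$ and $3T/4\le t<T$.
\end{lemma}

\pf In this proof constants may depend on $M_1$. They do not depend on
$y$ or $T'$, nor on three parameters that we choose in the following order: a
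large number $\Theta$, a large integer $n_0$, and a small radius $R_0$.

Let $y\in\bOmg$ and $T'\in[3T/4,T)$. We use the notation of
section~\ref{S.scale}, now with $\kappa=\frac94$. If $2\tau_0<T/4$, then by
Theorem~\ref{T.typeI} we can apply Lemma~\ref{L.step} with $M=M_1$ for every
$j$. This produces times $t_j$, and $\sum_j\delta_j\lesssim R_0^{\sigma'}$ for
some $\sigma'\in(0,\frac14]$. The interval $I_j'=[T'-\tau_j,T'-\tau_j/2]$ lies
in $[t_j,t_{j+1}]$. So summing \eqref{step2} gives
$\sum_j\int_{I_j'}\DD_j\lesssim1$. Hence there is $j<n_0$ with
$\int_{I_j'}\DD_j\lesssim1/n_0$. By Chebyshev's inequality and \eqref{ctrl2},
there is then a time $t_*\in I_j'$ at which
\begin{equation}\label{tstar}
\tau_j\DD_j\lesssim1/n_0,\qquad\tau_jG^2\lesssim1 ,
\end{equation}
where $G$ is taken at scale $R:=R_j$.

At time $t_*$, use coordinates $(\hat x,x_3)$ centered at $y$, with third axis
along the vector $e$ of Lemma~\ref{L.axis}. Let $D_\rho$ be the disk
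$|\hat x|<\rho$, and let $\bar u(\hat x)$ be the average of $u$ over
$|x_3|<R/4$. The cylinder $D_{R/4}\times(-R/4,R/4)$ lies in $B_{R/2}(y)$, so
\begin{equation}\label{ubar}
\|\bar u\|^2_{D_{R/4}}\lesssim1,\qquad
\|\grad\bar u\|^2_{D_{R/4}}\lesssim\DD_j .
\end{equation}
For each $|x_3|<R/4$, \eqref{axial} and \eqref{tstar} give
\begin{equation}\label{slice}
\|u(\cdot,x_3)-\bar u\|^2_{D_{R/4}}\le R\|\pa_eu\|^2_{B_R(y)}
\lesssim R^{2+2\alpha-9/4}+R\lesssim R_0^{1/4}.
\end{equation}
Since $\sqrt{\tau_j}=R^{9/8}$, for small $R_0$ we have
$2\Theta^2\sqrt{\tau_j}\le R/4$. So there is $k>j$ such that $\rho:=R_k$ lies in
$[\Theta\sqrt{\tau_j},2\Theta\sqrt{\tau_j})$, and $\Theta\rho\le R/4$. Compare
$\bar u$ with its mean over $D_{\Theta\rho}$. Poincar\'e's inequality,
\eqref{tstar} and \eqref{ubar} give
\[
\|\bar u\|^2_{D_\rho}\lesssim(\Theta\rho)^2\|\grad\bar u\|^2_{D_{\Theta\rho}}
+\Theta^{-2}\|\bar u\|^2_{D_{\Theta\rho}}\lesssim\Theta^4/n_0+\Theta^{-2}.
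\]
With \eqref{slice} we conclude that
$\EE_k(t_*)\lesssim R_0^{1/4}+\Theta^4/n_0+\Theta^{-2}$.

Next we apply Theorem~\ref{T.flux} at radius $\rho$ on $J=[t_*,T']$, with
$\tau=\tau_j$. We have $\tau_j\le\rho^2$, and for small $R_0$ also
$\rho^{2/(1-\alpha)}\le\rho^3\le\tau_j$. The bounds \eqref{ctrl} hold by
Theorem~\ref{T.typeI}, and $\Lambda\ge\Theta$. Since $t_k\ge t_{j+1}\ge t_*$, we
get $\EE_k(t_k)\le\EE_k(t_*)+C\Theta^{-1/2}$. Finally, \eqref{step1} and
\eqref{step2} carry this bound to all smaller scales:
\[
\EE_i(T')\lesssim\Theta^{-1/2}+\Theta^4/n_0+R_0^{\sigma'}\qquad(i\ge k).
\]
Choose $\Theta$, $n_0$ and $R_0$ in turn so that $\EE_i(T')\le\gamma/4$ for
$i\ge k$. Since $R_k\ge\sqrt{\tau_{n_0}}$, we obtain \eqref{small} at $t=T'$ with
$\rho_0=\frac12\sqrt{\tau_{n_0}}$. This radius is independent of $y$ and $T'$.
$\square$

\subsection{Proof of Theorem~\ref{T.main}}

Let $\gamma>0$, and let $\rho_0$ be given by Lemma~\ref{L.small}. Decreasing
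$\rho_0$, we may assume that each $x\in\Omg$ is the vertex of a cone in $\Omg$
with height $\rho_0$ and a fixed aperture. Let $3T/4\le t<T$, and let $\MM$ be
the Hardy-Littlewood maximal function of $|\grad^2u|{\bf 1}_\Omg$. Sobolev's
integral representation \cite[section 1.1.10]{Ma}, applied on the cone of height
$s\le\rho_0$, gives for $i=0,1$
\begin{align*}
|\grad^iu(x)|&\lesssim s^{-3-i}\int_{B_s(x)}|u|
+\int_{\Omg\cap B_s(x)}\frac{|\grad^2u(x')|}{|x-x'|^{1+i}}\,dx'\\
&\lesssim\gamma^{1/2}s^{-1-i}+s^{2-i}\MM(x).
\end{align*}
Following Hedberg \cite{He}, we choose
$s^3=\min(\rho_0^3,\gamma^{1/2}/\MM(x))$. Then
\[
|u|\,|\grad u|\lesssim\gamma s^{-3}\le\gamma^{1/2}\MM+\gamma\rho_0^{-3},
\]
with a constant depending only on $\Omg$. By the maximal theorem we can fix
$\gamma$ so small that
\[
\|u\cdot\grad u\|\le\tfrac1{12}\|\lap u\|+C\qquad(3T/4\le t<T).
\]
By \eqref{LLP} we also have $\|\grad\ps(u)\|\le\frac56\|\lap u\|+C\|\grad u\|$.
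Write \eqref{NS1} as $\pa_tu-\lap u=-\PP(u\cdot\grad u)-\grad\ps(u)$ and dot
with $-\lap u$. We obtain
\[
\frac12\frac d{dt}\|\grad u\|^2+\|\lap u\|^2
\le\Big(\frac{11}{12}\|\lap u\|+C\|\grad u\|+C\Big)\|\lap u\| .
\]
Hence $\frac d{dt}\|\grad u\|^2\le C(1+\|\grad u\|^2)$ on $[3T/4,T)$, and
Gronwall's inequality finishes the proof. $\square$

\medskip\noindent{\bf Proof of Corollary~\ref{C.weak}:} Let $[0,T_*)$ be the
maximal interval of existence of the strong solution with the same data, and
suppose $T_*\le T$. By weak-strong uniqueness \cite[Chapter V]{Soh}, $u$ agrees
with this solution on $[0,T_*)$. Since $\omega$ is continuous there, \eqref{H}
holds everywhere for $0<t<T_*$. Theorem~\ref{T.main} then contradicts the
maximality of $T_*$. $\square$

\medskip\noindent{\bf Remark.} The exponent $\frac13$ arises from
\eqref{kappa}, that is, from the first steps of the induction, where only the
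global energy is available. We do not claim that it is optimal. Our argument
does not decide whether, with no rate assumption, mere uniform continuity of
$\xi$ prevents singularities at a no-slip wall.

%%%-------------------------------------
\end{document}
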